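\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.18in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

\title[Blow-up for the Hasselmann equation]{Finite time blow-up for the Hasselmann equation with isotropic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Hasselmann's kinetic equation for gravity waves on deep water, with the exact interaction coefficient and without forcing or dissipation. We prove that every nonzero isotropic solution with bounded initial data of sufficient polynomial decay blows up in finite time. Wave action and energy are conserved up to that time, while a higher moment in the wavenumber becomes unbounded. This confirms, for isotropic spectra, the prediction of weak turbulence theory that a singularity forms at infinite wavenumber in finite time. Earlier results on this Cauchy problem were local in time. The proof splits the collision operator into a nonlocal diffusion and a multiplication operator, and pairs a weighted $L^2$ quantity with lower bounds that are transported to high frequencies.
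\end{abstract}

\maketitle

\section{Introduction}

The Hasselmann equation \cite{hasselmann} governs the wave action spectrum $n(t,k)$ of a random field of gravity waves on deep water, and it is the basis of numerical wave forecasting. For a spatially homogeneous sea without wind input or dissipation, $n:[0,t_*)\times\R^2\to[0,\infty)$ solves
\begin{equation}\label{e:main}
\partial_t n=Q(n),
\end{equation}
where, with $n_i=n(k_i)$ and $\om_i=|k_i|^{1/2}$,
\begin{equation}\label{e:Q}
\begin{split}
Q(n)(k_0)=c_0\int_{\R^6}T^2&\big[n_2n_3(n_0+n_1)-n_0n_1(n_2+n_3)\big]\\
&\times\delta(k_0+k_1-k_2-k_3)\,\delta(\om_0+\om_1-\om_2-\om_3)\dd k_1\dd k_2\dd k_3 .
\end{split}
\end{equation}
The constant $c_0>0$ only sets the unit of time. We write the interaction coefficient $T$ in the form due to Webb \cite{webb}, as corrected in \cite{dungey}; see also \cite{vledder}. Let $(\sigma_i,\xi_i)=(\om_i,k_i)$ for $i=0,1$, let $(\sigma_i,\xi_i)=-(\om_i,k_i)$ for $i=2,3$, and let $Z_{ij}=|\xi_i||\xi_j|-\xi_i\cdot\xi_j$. Then $T=-\frac14(\om_0\om_1\om_2\om_3)^{-1/2}W$, where
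\begin{equation}\label{e:W}
\begin{split}
W=\sum_{j=1}^3\bigg[&\frac{2(\sigma_0+\sigma_j)^2Z_{0j}Z_{ll'}}{|\xi_0+\xi_j|-(\sigma_0+\sigma_j)^2}
+\frac12(\xi_0\cdot\xi_j)(\xi_l\cdot\xi_{l'})-\frac14(\xi_0\cdot\xi_j+\xi_l\cdot\xi_{l'})(\sigma_0+\sigma_j)^4\bigg]\\
&+\frac52\prod_{i=0}^3|k_i|+\Big(\sum_{i=0}^3|k_i|\Big)\prod_{j=1}^3(\sigma_0+\sigma_j)^2
\end{split}
\end{equation}
and $\{j,l,l'\}=\{1,2,3\}$. A quotient whose denominator vanishes is set equal to zero.

Regular solutions conserve the action $\int n\dd k$ and the energy $\cE=\int|k|^{1/2}n\dd k$. Weak turbulence theory predicts that energy flows to short waves along the Kolmogorov-Zakharov spectrum $|k|^{-4}$ \cite{ZF}. The tail of this spectrum carries finite energy, so the cascade is expected to reach $|k|=\infty$ in finite time \cite{FS,ZLF}. To our knowledge, however, no solution of \eqref{e:main} has been proved to break down. We show here that all nonzero isotropic solutions do.

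We work in a mixed $L^2$ and $L^\infty$ space. With $\br k=(1+|k|^2)^{1/2}$, let
\[
\|h\|_{L^{p,m}}=\|\br k^mh\|_{L^p(\R^2)}\qquad\text{and}\qquad X^m=L^{2,m}\cap L^\infty .
\]
A \emph{solution} on $[0,t_*)$ is a nonnegative $n\in L^\infty_{\rm loc}([0,t_*);X^m)$ that satisfies the time-integrated form of \eqref{e:main}. There is a universal $m_0$ such that, for $m\geq m_0$, each nonnegative $n_{\rm in}\in X^m$ has a unique maximal solution, whose lifespan $t_*$ does not depend on $m$ (Proposition \ref{p:local}). A function of $k$ is \emph{isotropic} if it depends only on $|k|$.

\begin{theorem}\label{t:main}
Let $m\geq m_0$, and let $0\leq n_{\rm in}\in X^m$ be isotropic and nonzero. Then the maximal solution $n$ of \eqref{e:main} with $n(0)=n_{\rm in}$ has a finite lifespan $t_*$. Moreover,
\begin{equation}\label{e:blowup}
\int_0^{t_*}\!\!\int_{\R^2}|k|^{15/2}n^2\dd k\dd t=\infty
\qquad\text{and}\qquad
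\limsup_{t\to t_*}\int_{\R^2}|k|^{15/2}n(t,k)\dd k=\infty .
\end{equation}
\end{theorem}

The initial data may be smooth, compactly supported, and arbitrarily small. The first quantity in \eqref{e:blowup} is invariant under the scalings $n\mapsto\alpha\rho^{19/4}n(\alpha^2t,\rho k)$ of the equation. Since action is conserved, bounded wavenumbers make a bounded contribution to the second one. Its divergence is therefore due to transfer towards $|k|=\infty$.

Together with the stability of the flow, Theorem \ref{t:main} gives arbitrarily large growth for nearby spectra with no symmetry.

\begin{corollary}\label{c:growth}
Let $n_{\rm in}$ and $t_*$ be as in Theorem \ref{t:main}. For each $H>0$ there is $\eta>0$ such that no solution $\tilde n$ on $[0,t_*)$, isotropic or not, satisfies both $\|\tilde n(0)-n_{\rm in}\|_{L^2}\leq\eta$ and $\sup_{t<t_*}\|\tilde n(t)\|_{X^m}\leq H$.
\end{corollary}

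We do not prove blow-up for anisotropic data. We also do not continue the solution past $t_*$, so the emergence of the $|k|^{-4}$ tail and the subsequent loss of energy remain open.

\subsection{Related work}

The literature closest to Theorem \ref{t:main} falls into three groups.

\begin{itemize}
\item {\bf Short-time solutions.} Local well-posedness for four-wave equations with bounded interaction coefficient is due to Germain-Ionescu-Tran \cite{GIT}; see also \cite{AL}. For \eqref{e:main}, the growth of $T$ causes a loss of moments. Pan-Wu \cite{PW} proved the sharp upper bound on $T$ and constructed local solutions with weighted $L^2\cap L^\infty$ bounds. Deng-Ionescu-Pusateri \cite{DIP} recently established local well-posedness in Sobolev spaces. Our Proposition \ref{p:local} is a variant of these results, which we prove because we need its continuation criterion.

\item {\bf Singularities in other wave kinetic equations.} Escobedo-Vel\'azquez \cite{EV} proved condensation at $k=0$, and transfer of energy to infinity as $t\to\infty$, for the isotropic kinetic equation of the cubic Schr\"odinger equation. Staffilani-Tran \cite{ST1} treated more general dispersion relations. Cascades in finite time are known for isotropic three-wave equations (Soffer-Tran \cite{SoT}) and for mixed three- and four-wave models of a Bose gas \cite{ST2}. These equations have monotonicity formulas that come from the simple form of their kernels. We know of no analogue for \eqref{e:W}.

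\item {\bf Formal and numerical results for gravity waves.} Explosive fronts in systems of finite capacity were predicted by Falkovich-Shafarenko \cite{FS}; see \cite{PRZ} for simulations of the Hasselmann equation. The asymptotic form of $T$ for the interaction of long and short waves was found by Zakharov \cite{Z} and Geogjaev-Zakharov \cite{GZ}. The observation that long waves act on short ones as a diffusion also comes from the physics literature; see, for instance, \cite{KNPS}.
\end{itemize}

\subsection{Proof ideas}

Our starting point is the method of Henderson-Snelson-Tarfulea \cite{HST} for the non-cutoff Boltzmann equation. They write the collision operator as a nonlocal diffusion plus a multiplication operator and estimate the solution in two ways: in $L^\infty$ by comparison, and in weighted $L^2$ spaces by an energy estimate in which symmetry cancels the loss of moments. Interpolation between the two bounds controls the remaining terms. The operator \eqref{e:Q} has the same structure (a related splitting is used in \cite{PW}), and this method gives our local theory and continuation criterion. Unlike in \cite{HST}, we place the moments on the $L^2$ norm.

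To prove blow-up, we keep the splitting and the $L^2$ quantity, but estimate $n$ from below. Write an isotropic solution as a function of $\om=e^y$. Formally, waves of much lower frequency act at frequency $\om$ through
\[
\partial_tn=J\om^{-3}\partial_\om(\om^5\partial_\om n).
\]
Under this equation, action drifts to the right in $y$ with speed $4J$, gaining energy as it goes. We define $J(t,y)$ as the squared $L^2$ norm of a weighted spectrum, mollified at scale $e^{-y}$ in the \emph{period} $1/\om$. It increases with $y$, and its limit is a multiple of $\int|k|^{15/2}n^2\dd k$. The main point is that the harmful effect of all other interactions, whose sign we do not know, is bounded by $\partial_yJ$. If the solution were global, there would be a long block of frequencies, moving with the drift, across which $J$ is nearly constant on average in time. The waves in this block would acquire more energy than the system has.

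One difficulty is that a spectrum concentrated on thin rings produces almost no diffusion in some ranges of $y$. We show that $J$ increases sharply just beyond such a range. This lets us either cross it or wait until it disappears, at an affordable cost (Lemma \ref{l:block}).

Our lower bounds concern local averages of $\log n$, an idea of Nash \cite{nash}, and we integrate them along paths in the manner of Li-Yau \cite{LY}.

\subsection{Outline of the paper}

Section \ref{s:prelim} describes the collision kernel and the function $J$. Section \ref{s:main} states the estimates on $Q$ and deduces Theorem \ref{t:main} from them. They are proved in Section \ref{s:Q}, and the appendix contains the expansion of $T$. The constants implied by $\lesssim$ and $\approx$ depend at most on the exponents of the weights.

\section{Preliminaries}\label{s:prelim}

\subsection{The decomposition of $Q$}

Call $(k_0,\dots,k_3)$ \emph{resonant} if the vectors are nonzero and the arguments of both delta functions in \eqref{e:Q} vanish. For such a quadruple we write
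\[
\begin{gathered}
\om_0=A+d,\quad\om_2=A-d,\quad\om_1=B-d,\quad\om_3=B+d,\\
k_0=K+q,\quad k_2=K-q,\quad k_1=p-q,\quad k_3=p+q,
\end{gathered}
\]
and we set $M=\max\{A,B\}$, $\mu=\min\{A,B\}$, and $\Delta=\om_2-\om_0=\om_1-\om_3=-2d$. Then
\begin{equation}\label{e:identities}
\begin{aligned}
K\cdot q&=2Ad(A^2+d^2),&\qquad |K|^2+|q|^2&=A^4+6A^2d^2+d^4,\\
p\cdot q&=2Bd(B^2+d^2),& |p|^2+|q|^2&=B^4+6B^2d^2+d^4 .
\end{aligned}
\end{equation}
Call the quadruple \emph{ordered} if $|\om_0-\om_2|\leq|\om_0-\om_3|$, that is, if $2|d|\leq M-\mu$. In this case
\begin{equation}\label{e:geometry}
2M|d|\leq|q|\leq\mu^2+d^2\qquad\text{and}\qquad|d|\leq\mu/3 .
\end{equation}
The first two inequalities are triangle inequalities for $2q=k_0-k_2=k_3-k_1$. The third follows from them and $M\geq\mu+2|d|$. In particular, $\om_0\approx\om_2\approx A$, $\om_1\approx\om_3\approx B$, and $|\Delta|\lesssim\mu^2/M$.

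On resonant quadruples, $T$ is rotation invariant, homogeneous of degree three in the $k_i$, and invariant under the permutations $(01)$, $(23)$, and $(02)(13)$ of the indices. Beyond this, we use only the following lemma, which is proved in the appendix. The bound in (i) is due to \cite{PW}, and the leading term in (ii) to \cite{GZ,Z}.

\begin{lemma}\label{l:T}
The function $T$ is continuous on the resonant set. On ordered quadruples:
\begin{enumerate}[(i)]
\item $|T|\lesssim M^2\mu^4$.
\item If $A\geq B$, then $T=B^{-2}|p|^2\,K\cdot p+O(AB^5)$.
\item If $k_0=k_2$ and $k_1=k_3$ point in the same direction, then $T=M^2\mu^4$.
\end{enumerate}
\end{lemma}

Let $\Pi_{k_0}$ be twice the restriction to ordered quadruples of the measure $c_0T^2\delta\,\delta\dd k_1\dd k_2\dd k_3$ in \eqref{e:Q}, and let $\mathrm d\Pi=\mathrm d\Pi_{k_0}\dd k_0$. The measure $\Pi$ is invariant under $(02)(13)$, $(01)(23)$, and $(03)(12)$. Since the integrand in \eqref{e:Q} is symmetric in $k_2$ and $k_3$, we have $Q(n)=L_nn+V_nn$, where
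\[
L_nw(k_0)=\int n_1n_3(w_2-w_0)\dd\Pi_{k_0}\qquad\text{and}\qquad V_n(k_0)=\int n_2(n_3-n_1)\dd\Pi_{k_0}.
\]

\subsection{The isotropic kernel}

We regard isotropic functions as functions of $\om$, so that $\mathrm dk=4\pi\om^3\dd\om$. Define $S=S(\om_0,\om_1,\om_2,\om_3)$ on the set $\om_0+\om_1=\om_2+\om_3$ by
\[
\om_0^3\int h(\om_0,\dots,\om_3)\dd\Pi_{k_0}=\iint Sh\dd\om_1\dd\om_3 .
\]
It has the same symmetries as $\Pi$. Any three of the frequencies parametrize this set, with unit Jacobian. Let $x=2M|d|/(\mu^2+d^2)$.

\begin{lemma}\label{l:S}
For a suitable choice of $c_0$, which we fix, the following hold.
\begin{enumerate}[(i)]
\item $S\lesssim M^8\mu^{12}\log(2/x)\1_{x\leq1}$. Hence, if one of $\om_0,\om_2$ and one of $\om_1,\om_3$ are held fixed,
\begin{equation}\label{e:SLp}
\|S\|_{L^1(\mathrm d\Delta)}\lesssim M^7\mu^{14}\qquad\text{and}\qquad\|S\|_{L^2(\mathrm d\Delta)}\lesssim M^{15/2}\mu^{13},
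\end{equation}
where $M$ and $\mu$ now stand for the larger and the smaller of the fixed frequencies.
\item There are $\eps_0>0$ and even, nonnegative $\vartheta_\pm\in C_c^\infty(\R)$, with $\int\vartheta_-\geq0.99$, $\int\vartheta_+\leq1.01$, and $\vartheta_-(\zeta)\gtrsim\zeta^2$ for $|\zeta|\leq1/2$, such that if $\om_1,\om_3\leq\eps_0\om_0$, then
\[
\vartheta_-(\zeta)\leq\frac{S\Delta^2}{2\om_0^6(\om_1\om_3)^8}\leq\vartheta_+(\zeta),\qquad\text{where }\zeta=\om_0\Big(\frac1{\om_1}-\frac1{\om_3}\Big).
\]
\item For each compact $I\subset(0,\infty)$ there is $c>0$ such that $S(\om_0,\om_1,\om_2,\om_3)+S(\om_0,\om_1,\om_3,\om_2)\geq c$ whenever $\om_0,\om_1\in I$ and $|\Delta|\leq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ and $k'$ range over circles of radii $\alpha$ and $\alpha'$. The map $(k,k')\mapsto z=k-k'$ is two-to-one, and the image of the angular measure has density $4[((\alpha+\alpha')^2-|z|^2)(|z|^2-(\alpha-\alpha')^2)]^{-1/2}$. Apply this to $k_0-k_2$ and $k_3-k_1$. For ordered frequencies with $A\geq B$, we get
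\begin{equation}\label{e:S}
S=c_0'(\om_0\om_1\om_2\om_3)^3\int_{e_2}^{e_3}\overline{T^2}\,\prod_{i=1}^4|\varrho-e_i|^{-1/2}\dd\varrho
\end{equation}
if $x<1$, and $S=0$ if $x>1$. Here $c_0'$ is a fixed multiple of $c_0$, $\overline{T^2}$ is the mean of $T^2$ over the four configurations with a given $q$ of length $\sqrt\varrho$, and
\[
e_1=4B^2d^2,\qquad e_2=4A^2d^2,\qquad e_3=(B^2+d^2)^2,\qquad e_4=(A^2+d^2)^2 .
\]

Without the factor $\overline{T^2}$, the integral equals $2[(e_4-e_2)(e_3-e_1)]^{-1/2}\approx A^{-2}B^{-2}$ times the complete elliptic integral of the first kind with complementary modulus
\[
\varkappa=\Big(\frac{(e_4-e_3)(e_2-e_1)}{(e_4-e_2)(e_3-e_1)}\Big)^{1/2}\approx\frac{|d|(A-B)}{B^2}\gtrsim x^2 .
\]
For the last inequality, use $A-B\geq2|d|$ when $A\leq2B$. The elliptic integral is $O(\log(2/\varkappa))$, so (i) follows from Lemma \ref{l:T}.(i).

For (ii), take $B=1$ by homogeneity, and write $|q|=(1+d^2)r$ with $x<r<1$. By \eqref{e:identities}, the components of $K/A^2$ and $p$ along $q$ are $\pm x/r+O(A^{-1})$ and $O(A^{-1})$. Also, $|K|=A^2+O(1)$ and $|p|^2=1-r^2+O(A^{-2})$. Lemma \ref{l:T}.(ii) then gives $A^{-4}T^2=(1-x^2/r^2)(1-r^2)^3+O(A^{-1})$. Since $e_1\leq A^{-2}\varrho$, formula \eqref{e:S} becomes
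\[
S=2c_0'A^8\big(s(x)+O(A^{-1}\log(2/x))\big),\qquad s(x)=\int_x^1r^{-2}(r^2-x^2)^{1/2}(1-r^2)^{5/2}\dd r .
\]
The function $s$, extended by zero for $x\geq1$, is continuous and nonincreasing. It is comparable to $\log(2/x)$ on $(0,x_0]$ for each $x_0<1$. If $x\leq1$ or $|\zeta|\leq1$, then $|\zeta|=x(1+O(A^{-2}))$. Choose $c_0$ so that $\vartheta(\zeta)=c_0'\zeta^2s(|\zeta|)$ has integral one. Take $\vartheta_+$ strictly larger than $\vartheta$ on $[-2,2]$. For a small $\eta>0$, take $\vartheta_-=c_0'\zeta^2s_-(\zeta)$, where $s_-$ is smooth, positive on $[-1/2,1/2]$, and at most $(1-\eta)s((1+\eta)|\zeta|)$. Both can be chosen with the required integrals, and (ii) then holds for small $\eps_0$.

The sum in (iii) is given by \eqref{e:S} with no ordering restriction, after exchanging $A$ and $B$ if necessary. Suppose that $\eta\leq|q|\leq2\eta$ and $|d|\leq\eta^2$. By \eqref{e:identities}, $K$ and $p$ are orthogonal to $q$ up to an angle $O(\eta)$. Two of the four configurations are thus within $O(\eta)$ of the one in Lemma \ref{l:T}.(iii). For $\eta$ small depending on $I$, continuity bounds $\overline{T^2}$ from below on this range of $|q|$, which proves (iii).
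\end{proof}

\subsection{A mollified $L^2$ norm}\label{s:J}

Let $0\leq f\in L^1\cap L^2(\R)$ be supported in $[0,\infty)$, and let $\hat f$ be its unitary Fourier transform. For $y\in\R$ and $a=e^y$, define
\[
J(y)=\frac a2\iint e^{-a|\tau-\tau'|}f(\tau)f(\tau')\dd\tau\dd\tau'=\int\frac{a^2}{a^2+\xi^2}|\hat f(\xi)|^2\dd\xi,
\]
and
\[
D^\pm(\om)=\om\iint\vartheta_\pm(\om(\tau-\tau'))f(\tau)f(\tau')\dd\tau\dd\tau',\qquad D(y)=\min_{|\log\om-y|\leq2}D^-(\om).
\]

\begin{lemma}\label{l:J}
The following hold, with universal constants.
\begin{enumerate}[(i)]
\item $J$ increases to $J_\infty=\|f\|_{L^2}^2$, $J'\leq2J$, and $J'(y)\lesssim J(y+1)-J(y)$.
\item $D(y)\geq0.99J(y)-CJ'(y)$, and $D^+(\om)\leq1.01J(y)+CJ'(y)$ if $|\log\om-y|\leq3$.
\item $E(y):=a\big(\int\min\{1,(a\tau)^{-6}\}f(\tau)\dd\tau\big)^2\lesssim J'(y)$.
\item There is $c_1\in(0,1)$ such that if $\rho\geq0$ and $J(y+\rho)\leq c_1e^\rho J(y)$, then $D(y)\gtrsim e^{-2\rho}J(y)$.
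\end{enumerate}
\end{lemma}

\begin{proof}
We have $J'(y)=\int2a^2\xi^2(a^2+\xi^2)^{-2}|\hat f|^2\dd\xi$, and hence $|J''|\leq2J'$. This gives (i). Next, $D^\pm(a)=\int\Theta_\pm(\xi/a)|\hat f|^2\dd\xi$, where $\Theta_\pm$ is an even Schwartz function with $\Theta_\pm(0)=\int\vartheta_\pm$. Since
\[
\Big|\Theta_\pm(\xi)-\frac{\Theta_\pm(0)}{1+\xi^2}\Big|\lesssim\frac{\xi^2}{(1+\xi^2)^2},
\]
we get $|D^\pm(a)-\Theta_\pm(0)J(y)|\lesssim J'(y)$. With $|J''|\leq2J'$, this gives (ii).

For (iii), fix $\Psi\in H^1(\R)$ with $\Psi\geq\min\{1,\tau^{-6}\}$ on $(0,\infty)$, $\int\br\tau|\Psi|<\infty$, and $\int_\R\Psi=0$. This is possible because $\Psi$ may be negative on $(-\infty,0)$, where $f=0$. By Plancherel's theorem and Cauchy-Schwarz,
\[
E(y)\leq a\Big(\int\Psi(a\tau)f(\tau)\dd\tau\Big)^2\leq J'(y)\int\frac{(1+\xi^2)^2}{2\xi^2}|\hat\Psi(\xi)|^2\dd\xi\lesssim J'(y).
\]

For (iv), let $\Gamma(b)=a\iint_{a|\tau-\tau'|\leq b}f(\tau)f(\tau')\dd\tau\dd\tau'$ and $b_0=e^{-2}/2$. Cut $\R$ into intervals of length $b_0/a$, and let $f_j$ be the integral of $f$ over the $j$th one. Young's inequality for sequences gives $J(y)\lesssim a\sum f_j^2\leq\Gamma(b_0)$. On the other hand, $\Gamma(e^{-\rho})\leq2e^{1-\rho}J(y+\rho)\leq2ec_1J(y)$. Hence $\Gamma(b_0)-\Gamma(e^{-\rho})\gtrsim J(y)$ if $c_1$ is small. Finally, $\vartheta_-(\om(\tau-\tau'))\gtrsim e^{-2\rho}$ when $e^{-\rho}<a|\tau-\tau'|\leq b_0$ and $|\log\om-y|\leq2$.
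\end{proof}

For an isotropic solution $n$, we always use these definitions with $f(t,\tau)=\tau^{-10}n(t,1/\tau)\1_{\tau>0}$. Thus
\[
f\,|\mathrm d\tau|=\om^8n\,|\mathrm d\om|\qquad\text{and}\qquad J_\infty(t)=\int_0^\infty\om^{18}n^2\dd\om=\frac1{4\pi}\int_{\R^2}|k|^{15/2}n^2\dd k .
\]
We write $J'=\partial_yJ$. A subscript $\beta$, as in $J_\beta$ or $D_\beta$, means that $n$ is replaced by $n\1_{\om\leq\beta}$. Note that $J_\beta$ increases to $J$ as $\beta\to\infty$.

\section{Proof of the main theorem}\label{s:main}

\subsection{Main estimates on $Q$}

We need upper bounds to construct and continue solutions, and a lower bound to exclude global ones. Both propositions below are proved in Section \ref{s:Q}. Let
\[
\cA[n]=\operatorname*{ess\,sup}_{k_0}\int\big[n_2(n_1+n_3)+(d/A)^2n_1n_3\big]\dd\Pi_{k_0},
\]
so that $\|V_n\|_{L^\infty}\leq\cA[n]$.

\begin{proposition}\label{p:upper}
There are $r\geq2$ and $m_0\geq r+4$ such that the following hold for $0\leq n\in X^{m_0}$.
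\begin{enumerate}[(i)]
\item $\cA[n]\lesssim\|n\|_{X^{m_0}}^2$ and $\int n_1n_3\dd\Pi_{k_0}\lesssim\br{k_0}^2\|n\|_{X^{m_0}}^2$. For $m\geq0$,
\[
\Big\|\int n_1n_3(|w_0|+|w_2|)\dd\Pi_{k_0}\Big\|_{L^{2,m}}\lesssim\|n\|_{X^{m_0}}^2\|w\|_{L^{2,m+2}} .
\]
\item If $\phi=\min\{\br k,R\}^m$ with $m\geq0$, and $w\in L^{2,2}$, then, uniformly in $R\geq1$,
\[
\int\phi^2w\,(L_nw+V_nw)\dd k\lesssim\cA[n]\,\|\phi w\|_{L^2}^2 .
\]
\item If $i,j,l\in\{0,1,2,3\}$ are distinct and $\{j,l\}\neq\{1,3\}$, then
\[
\Big\|\int|w_i|n_jn_l\dd\Pi_{k_0}\Big\|_{L^{2,r}}\lesssim\|n\|_{X^{m_0}}^2\|w\|_{L^{2,r}} .
\]
\item If $n$ is isotropic, then $\cA[n]\lesssim J_\infty$ and $\|V_n\|_{L^\infty}\lesssim(1+\|n\|_{L^{1,15/2}})^2\log(2+\|n\|_{L^\infty})$.
\end{enumerate}
Parts (i)--(iii) also hold, uniformly in $N$, with $\1_{M\leq N}\Pi$ in place of $\Pi$.
\end{proposition}

Fix $0\leq\chi\in C_c^\infty(-2,2)$ with $\int\chi^2=1$ and $\int(\chi')^2\leq1$. This is possible because the first Dirichlet eigenvalue of $(-2,2)$ is $\pi^2/16$. For an isotropic solution $n$ and $\lambda\in(0,1]$, define
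\[
g(t,y)=\int_0^\infty\chi(\log\om-y)^2\log\big(\om^5(n(t,\om)+\lambda)\big)\frac{\mathrm d\om}\om .
\]
By Jensen's inequality, $g$ is controlled by the energy:
\begin{equation}\label{e:jensen}
e^{g(t,y)}\lesssim\int_{e^{y-2}}^{e^{y+2}}\om^4n\dd\om+\lambda e^{5y}\lesssim\cE+\lambda e^{5y}.
\end{equation}

\begin{proposition}\label{p:lower}
There are universal constants $C$ and $\eps_1>0$ such that the following hold at every $(t,y)$ with $y\geq0$.
\begin{enumerate}[(i)]
\item $\partial_tg\geq-CJ$.
\item If $v\geq0$, $0<\beta\leq\eps_1e^y$, and $D_\beta>0$, then
\begin{equation}\label{e:HJ}
\partial_tg+v\,\partial_yg\geq3v-\frac{v^2}{3D_\beta}-6J-CJ'-C\beta e^{-y}v\Big(\frac J{D_\beta}\Big)^3\big(1+\cE+|\log\lambda|\big).
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Solving the equation for short times}

\begin{proposition}\label{p:local}
Let $m\geq m_0$ and $0\leq n_{\rm in}\in X^m$. There is a unique maximal solution $n$ with $n(0)=n_{\rm in}$. It belongs to $C^1([0,t_*);L^2)\cap C([0,t_*);L^{2,m-2})$, conserves action and energy, and is isotropic if $n_{\rm in}$ is. It satisfies
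\begin{equation}\label{e:apriori}
\|n(t)\|_{L^\infty}\leq\|n_{\rm in}\|_{L^\infty}\exp\int_0^t\|V_n\|_{L^\infty},\qquad
\|n(t)\|_{L^{2,m}}\leq\|n_{\rm in}\|_{L^{2,m}}\exp\Big(C_m\int_0^t\cA[n]\Big).
\end{equation}
If $t_*<\infty$, then $\|n(t)\|_{X^{m_0}}\to\infty$ as $t\to t_*$.
\end{proposition}

\begin{proof}
In this proof, (i)--(iii) refer to Proposition \ref{p:upper}.

\medskip
{\bf Step One: a priori bounds.} By (i), any solution is locally Lipschitz in time with values in $L^{2,m-2}$. The second bound in \eqref{e:apriori} follows from (ii) with $w=n$, Gr\"onwall's inequality, and the limit $R\to\infty$. For the first, call its right-hand side $\bar n(t)$ and let $h=(n-\bar n)_+$. Then
\[
\int hL_nn\dd k=-\frac12\int n_1n_3(n_2-n_0)(h_2-h_0)\dd\Pi\leq0 .
\]
Hence $\frac{\mathrm d}{\mathrm dt}\|h\|_{L^2}^2\leq2\|V_n\|_{L^\infty}\|h\|_{L^2}^2$, and so $h=0$.

By (i) and (iii), the integral of each monomial in $Q(n)$ lies in $L^{2,r}\subset L^{1,1/2}$. We may therefore use the symmetries of $\Pi$ to see that $\int Q(n)\dd k=\int|k|^{1/2}Q(n)\dd k=0$.

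\medskip
{\bf Step Two: stability.} Let $w=n-\tilde n$. Then $Q(n)-Q(\tilde n)=L_nw+V_nw+\mathcal R$, where
\[
\mathcal R=\int\big[(w_1n_3+\tilde n_1w_3)(\tilde n_2-\tilde n_0)+\tilde n_0w_2(n_3-n_1)+\tilde n_0\tilde n_2(w_3-w_1)\big]\dd\Pi_{k_0}.
\]
Every term of $\mathcal R$ is covered by (iii), applied to $n+\tilde n$. Thus, on bounded sets of nonnegative functions in $X^{m_0}$, the map $Q$ is Lipschitz from $L^{2,r}$ to $L^2$. It follows that solutions are $C^1$ in time with values in $L^2$. For two solutions, (ii) and (iii) give
\begin{equation}\label{e:stability}
\frac{\mathrm d}{\mathrm dt}\|w\|_{L^{2,r}}^2\lesssim\|n+\tilde n\|_{X^{m_0}}^2\|w\|_{L^{2,r}}^2 .
\end{equation}
This proves uniqueness. Isotropy follows from rotation invariance.

\medskip
{\bf Step Three: existence.} Let $Q^N$ be the operator defined by $\1_{M\leq N}\Pi$. The truncated measures $\Pi_{k_0}$ have bounded mass, by (i), and vanish for large $k_0$. Hence $\partial_tn^N=Q^N((n^N)_+)$ is a locally Lipschitz ordinary differential equation in $X^m$. Its right-hand side is nonnegative where $n^N\leq0$, so $n^N\geq0$. By Step One and (i), the $n^N$ are bounded in $X^m$ on a time interval that depends only on $\|n_{\rm in}\|_{X^{m_0}}$.

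For $N'>N$, each monomial in $(Q^{N'}-Q^N)(n^N)$ has a factor at a frequency of at least $2N/3$. By (i) and (iii), this difference is bounded in $L^{2,r}$ by a multiple of $\|n^N\1_{\om\geq2N/3}\|_{L^{2,r+2}}=O(N^{-1})$. Adding it as a source in \eqref{e:stability}, we find that $n^N$ is Cauchy in $C_tL^{2,r}$. By Step Two, the limit is a solution. The last assertion follows from the lower bound on the existence time.
\end{proof}

\subsection{Moving through a block of frequencies}

The next lemma is an averaged form of Proposition \ref{p:lower} in which $D_\beta$ no longer appears.

\begin{lemma}\label{l:block}
Let $n$ be a nonzero isotropic solution. There are a universal $C_0\geq1$ and $\ell_0=\ell_0(\cE)\geq2$ with the following property. Let $\ell\geq\ell_0$, $|\log\lambda|\leq\ell^3$, and
\[
G(t,Y)=\frac1\ell\int_Y^{Y+\ell}g(t,y)\dd y .
\]
Given $t$, $y_-\geq0$, and $y_+\geq y_-+5\ell$, let $J_\pm=J(t,y_\pm)$. Set $v=4J_-$ if $J_+\leq\ell J_-$, and $v=0$ otherwise. Then, for $Y\in[y_-+2\ell,y_-+3\ell]$,
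\[
\partial_tG+v\,\partial_YG\geq\tfrac14J_--C_0(J_+-J_-).
\]
\end{lemma}

\begin{proof}
Note that $J_->0$, since action is conserved. Let $\eta>0$ be a small universal constant, to be fixed in case two. When $J_+\geq(1+\eta)J_-$, it is enough to prove the lower bound $-CJ_+$.

\medskip
{\bf Case one: $J_+>\ell J_-$.} Here $v=0$, and Proposition \ref{p:lower}.(i) gives $\partial_tG\geq-CJ_+$.

\medskip
In the other two cases $J_+\leq\ell J_-$, and we average \eqref{e:HJ} over $y\in[Y,Y+\ell]$ with $\beta=e^{y_-+\ell}$. The part of $f$ removed by the truncation is supported in $[0,1/\beta]$. The value of $J(y_-)$ for that part alone is at most
\[
\frac{e^{y_-}}2\Big(\int_0^{1/\beta}f\dd\tau\Big)^2\leq e^{1-\ell}J(\log\beta)\leq\ell e^{1-\ell}J_- .
\]
Since $\sqrt{J(y_-)}$ is a norm of $f$, we obtain, for large $\ell$,
\begin{equation}\label{e:Jbeta}
(1-\eta)J_-\leq J_\beta\leq J\leq J_+\qquad\text{on }[y_-,y_+].
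\end{equation}
For $y\in[Y,Y+\ell]$, define $\rho\geq0$ by $c_1e^\rho J_\beta(y)=J_+$. Then $e^\rho\lesssim\ell$, so $y+\rho\leq y_+$, and Lemma \ref{l:J}.(iv) gives
\begin{equation}\label{e:Dcrude}
D_\beta(y)\gtrsim J_\beta(y)^3J_+^{-2}.
\end{equation}
In particular, $J/D_\beta\lesssim\ell^3$. The last term in \eqref{e:HJ} thus has size at most $Ce^{-\ell}\ell^9(1+\cE+\ell^3)J_-$, which is less than $\eta J_-$ if $\ell_0$ is large.

\medskip
{\bf Case two: $J_+\leq(1+\eta)J_-$.} By \eqref{e:Jbeta} and Lemma \ref{l:J}.(i), we have $J'+J_\beta'\lesssim\eta J_-$ on $[Y,Y+\ell]$. Lemma \ref{l:J}.(ii) gives $D_\beta\geq(0.99-C\eta)J_-$ there. The right-hand side of \eqref{e:HJ} is therefore at least
\[
\Big(12-\frac{16}{2.97}-6-C\eta\Big)J_-\geq\frac14J_-,
\]
once $\eta$ is small.

\medskip
{\bf Case three: $(1+\eta)J_-<J_+\leq\ell J_-$.} Let $\rho_0=\log(2/c_1)$. If $J_\beta(y+\rho_0)\leq2J_\beta(y)$, then $D_\beta(y)\gtrsim J_-$ by Lemma \ref{l:J}.(iv). At the remaining points we use \eqref{e:Dcrude}. In either event,
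\[
\frac1{D_\beta(y)}\lesssim\frac1{J_-}+J_+^2\big(J_\beta(y)^{-3}-J_\beta(y+\rho_0)^{-3}\big).
\]
By monotonicity, the difference in parentheses has integral at most $\rho_0J_\beta(Y)^{-3}$ over $[Y,Y+\ell]$. Hence
\[
\frac1\ell\int_Y^{Y+\ell}\frac{v^2}{D_\beta}\dd y\lesssim J_-+\frac{J_+^2}{\ell J_-}\lesssim J_+ .
\]
The other terms in \eqref{e:HJ} are bounded below by $-CJ_+$, since $J'\leq2J$.
\end{proof}

\subsection{Excluding global solutions: the proof of Theorem \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:main}]
In Steps One to Four we suppose that $t_*=\infty$ and derive a contradiction.

\medskip
{\bf Step One: positivity.} Choose $b>0$ with $\int_b^{2b}n_{\rm in}\dd\om>0$, and let $I=[b,R]$ with $R>2b$. In this step, $c>0$ may depend on $R$ and on the solution. By Proposition \ref{p:upper}.(i), the loss rate $\int n_1(n_2+n_3)\dd\Pi_{k_0}$ is bounded on $[0,1]\times I$. On this set, Duhamel's formula gives
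\[
n(t,\om_0)\geq c\,n_{\rm in}(\om_0)+c\int_0^t\!\!\iint Sn_1n_2n_3\dd\om_1\dd\om_3\dd t' .
\]
The autocorrelation of $n_{\rm in}\1_I$ is continuous and is positive at zero. Symmetrizing in $\om_2,\om_3$ and using Lemma \ref{l:S}.(iii), we find
\[
n(t,\om)\geq c\int_0^t\int_{I\cap[\om-c,\om+c]}n(t',\om')\dd\om'\dd t'\qquad\text{for a.e. }\om\in I .
\]
Cut $I$ into finitely many intervals of length at most $c/2$. If the integral of $n(t)$ over one of them is bounded below by a positive multiple of $t^j$, then $n(t)$ is bounded below by a positive multiple of $t^{j+1}$ on that interval and its neighbors. The hypothesis holds with $j=0$ for at least one interval, so $n(1)$ has a positive lower bound on $I$. As $R$ is arbitrary, there is $y_0\geq0$ such that
\begin{equation}\label{e:seed}
\inf_{0<\lambda\leq1}g(1,y)>-\infty\qquad\text{for every }y\geq y_0 .
\end{equation}

\medskip
{\bf Step Two: the total drift is infinite.} We claim that
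\begin{equation}\label{e:drift}
\int_1^\infty J(t,y_0)\dd t=\infty .
\end{equation}
Otherwise, \eqref{e:seed} and Proposition \ref{p:lower}.(i) bound $g(t,y_0)$ from below, uniformly in $t\geq1$ and $\lambda$. Letting $\lambda\to0$ in \eqref{e:jensen}, we see that the integral of $n(t)$ over $[e^{y_0-2},e^{y_0+2}]$ stays above a positive constant. So does $J(t,y_0)$, by its definition, and the integral in \eqref{e:drift} diverges after all.

\medskip
{\bf Step Three: a lower bound on the tail.} Fix the universal constants $\theta=1/(88C_0)$ and $\kappa=\theta/22$. We claim that there are $t_0>1$ and $z_0\geq y_0$ such that
\begin{equation}\label{e:tail}
g(t_0,y)\geq-\frac\kappa{64}z^2\qquad\text{whenever }z\geq z_0,\quad y\in[z,2z],\quad\text{and }\lambda=e^{-z^2}.
\end{equation}
By \eqref{e:drift}, we can choose $t_0$ so that $s_0:=\int_1^{t_0}J_\infty\dd t\geq512/\kappa$. The map $t\mapsto f(t)$ is continuous in $L^2$ and never vanishes. By Dini's theorem, $J_\beta(t,y)/J_\infty(t)\to1$ uniformly on $[1,t_0]$ as $\beta,y\to\infty$. Lemma \ref{l:J}.(i)--(ii) then provides $\beta$ and $y_1\geq y_0$ such that $D_\beta\geq J_\infty/2$ on $[1,t_0]\times[y_1,\infty)$. Keeping $\beta$ fixed, we may increase $y_1$ to make $\beta e^{-y_1}$ as small as we wish.

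Let $z\geq y_1$. Integrate \eqref{e:HJ} along the path from $(1,y_1)$ to $(t_0,y)$ with speed $v(t)=(y-y_1)J_\infty(t)/s_0$. Along this path, the factor $\beta e^{-y}v$ in \eqref{e:HJ} has integral at most $\beta e^{-y_1}$. Hence, with a universal $C$,
\[
g(t_0,y)\geq g(1,y_1)-\frac{8z^2}{3s_0}-Cs_0-C\beta e^{-y_1}(1+\cE+z^2).
\]
Fix $y_1$ so that $C\beta e^{-y_1}\leq\kappa/192$. Since $8/(3s_0)\leq\kappa/192$ as well, \eqref{e:tail} follows from \eqref{e:seed} when $z_0$ is large. We are free to increase $z_0$ further.

\medskip
{\bf Step Four: a block that gains too much energy.} For $t\geq t_0$, let $U(t,z)$ solve
\[
\partial_tU=4J(t,z+U),\qquad U(t_0,z)=0 .
\]
On bounded time intervals, $J$ is continuous, bounded, and Lipschitz in $y$. Hence $U(t,\cdot)$ is well defined, continuous, and bounded. It is nondecreasing because $J(t,\cdot)$ is. By \eqref{e:drift}, there is $t_1$ with $U(t_1,z_0)\geq\kappa z_0^2$. Since $U(t_1,\cdot)$ is bounded, there is a largest $z\geq z_0$ with $U(t_1,z)=\kappa z^2$. Set
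\[
\ell=\theta z,\qquad\lambda=e^{-z^2},\qquad y_-(t)=z+U(t,z),\qquad y_+(t)=z+5\ell+U(t,z+5\ell).
\]
Then $y_+\geq y_-+5\ell$. If $z_0$ is large, we also have $\ell\geq\ell_0$ and $|\log\lambda|\leq\ell^3$. Define $J_\pm(t)$ and $v(t)$ as in Lemma \ref{l:block}. The maximality of $z$ gives $U(t_1,z+5\ell)\leq\kappa(1+5\theta)^2z^2$, and so
\begin{equation}\label{e:budget}
4\int_{t_0}^{t_1}J_-\dd t=\kappa z^2\qquad\text{and}\qquad4\int_{t_0}^{t_1}(J_+-J_-)\dd t\leq11\theta\kappa z^2=\frac{\ell^2}2 .
\end{equation}

Let $Y(t)=z+3\ell+\int_{t_0}^tv$. This path falls behind $y_-+3\ell$ only while $J_+>\ell J_-$. By \eqref{e:budget},
\[
0\leq y_-(t)+3\ell-Y(t)\leq\frac4{\ell-1}\int_{t_0}^{t_1}(J_+-J_-)\dd t\leq\ell\qquad\text{for }t\in[t_0,t_1].
\]
Thus Lemma \ref{l:block} applies along the whole path. Since $[z+3\ell,z+4\ell]\subset[z,2z]$, we conclude from \eqref{e:tail} and \eqref{e:budget} that
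\[
G(t_1,Y(t_1))\geq\Big(-\frac1{64}+\frac1{16}-\frac{11}4C_0\theta\Big)\kappa z^2=\frac\kappa{64}z^2 .
\]
On the other hand, $Y(t_1)+\ell\leq2z+\kappa z^2$, so $\lambda e^{5y}\leq1$ on the final window if $z_0$ is large. By \eqref{e:jensen}, $G(t_1,Y(t_1))\leq C+\log(1+\cE)$. For large $z_0$ this is a contradiction. Therefore $t_*<\infty$.

\medskip
{\bf Step Five: the proof of \eqref{e:blowup}.} If $\int_0^{t_*}J_\infty\dd t$ were finite, then \eqref{e:apriori} and Proposition \ref{p:upper}.(iv) would bound $n$ in $X^m$ on $[0,t_*)$, contrary to Proposition \ref{p:local}. This proves the first assertion.

Suppose that the second one fails. Since action is conserved, $\|n\|_{L^{1,15/2}}$ is then bounded on $[0,t_*)$. By \eqref{e:apriori} and Proposition \ref{p:upper}.(iv), $h(t)=\log(2+\|n(t)\|_{L^\infty})$ satisfies $h(t)\leq C+C\int_0^th$. Hence $n$ is bounded, and so is $J_\infty\lesssim\|n\|_{L^\infty}\|n\|_{L^{1,15/2}}$. This contradicts the first assertion.
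\end{proof}

\begin{proof}[Proof of Corollary \ref{c:growth}]
Otherwise, there are solutions on $[0,t_*)$, bounded by $H$ in $X^m$, whose initial data converge to $n_{\rm in}$ in $L^2$, and hence in $L^{2,r}$. By \eqref{e:stability}, they converge to $n$ in $L^{2,r}$ at each $t<t_*$. Lower semicontinuity gives $\|n(t)\|_{X^m}\leq H$ for all $t<t_*$, contrary to Proposition \ref{p:local}.
\end{proof}

\section{Estimates on $Q$: the proofs of Propositions \ref{p:upper} and \ref{p:lower}}\label{s:Q}

\subsection{Bounds in the mixed space: the proof of Proposition \ref{p:upper}.(i)--(iii)}

\begin{proof}
{\bf Step One: the marginals of $\Pi_{k_0}$.} Fix $k_0$ and one other vector $k_j$. The remaining vectors $k_l$ and $k_{l'}$ have a prescribed sum or difference, which we may assume is nonzero. As a function of $k_l$, the argument of the last delta function in \eqref{e:Q} has a gradient of length
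\[
\frac12\Big|\frac{k_l}{\om_l^3}-\frac{k_{l'}}{\om_{l'}^3}\Big|\gtrsim\frac{|k_l-k_{l'}|}{\max\{\om_l,\om_{l'}\}^2\min\{\om_l,\om_{l'}\}},
\]
as one checks by squaring both sides in polar coordinates. After clearing the roots, its zero set lies in an algebraic curve of bounded degree. By Crofton's formula, this curve has length $O(R)$ in a disc of radius $R$. We apply the coarea formula and Lemma \ref{l:T}.(i), taking $l=1$ if $j\in\{2,3\}$ and $l=2$ if $j=1$, and summing over dyadic values of $B$ when $j=2$. The density of $k_j$ under $\Pi_{k_0}$ is then bounded by a multiple of
\[
\begin{aligned}
&\om_0^4\om_3^{11}+\om_3^{17}|k_0-k_3|^{-1}&&\text{for }j=3,\\
&\om_2^{17}|k_0-k_2|^{-1}&&\text{for }j=2,\text{ on the set }B\leq10A,\\
&\om_1^{15}&&\text{for }j=1,\text{ on the set }B>10A .
\end{aligned}
\]
The function $|k_0-k|^{-1}\br k^{-2}$ is bounded in $L^{3/2}(\mathrm dk)$, uniformly in $k_0$. By H\"older's inequality, for each $\alpha\geq0$ there is $\alpha'$ such that, for all $h\geq0$,
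\begin{align}
\int\br B^\alpha h_3\dd\Pi_{k_0}&\lesssim\br{k_0}^2\|h\|_{L^{3,\alpha'}},\label{e:m1}\\
\int\br M^\alpha h_2(h_1+h_3)\dd\Pi_{k_0}&\lesssim\|h\|_{L^\infty}\|h\|_{L^{3,\alpha'}}.\label{e:m2}
\end{align}
In \eqref{e:m2}, the factor placed in $L^\infty$ is $h_1+h_3$ when $B\leq10A$, and $h_2$ when $B>10A$. We use these bounds for finitely many universal values of $\alpha$. The interpolation inequality
\[
\|h\|_{L^{3,2m/3}}\leq\|h\|_{L^\infty}^{1/3}\|h\|_{L^{2,m}}^{2/3}
\]
shows that $X^{m_0}$ controls all of the resulting norms if $m_0$ is large.

\medskip
{\bf Step Two: the proofs of (i) and (ii).} By \eqref{e:geometry}, $(d/A)^2\lesssim\br B^4\br{k_0}^{-2}$. The first two bounds in (i) follow from \eqref{e:m1} and \eqref{e:m2}. For the third, the term with $w_0$ is then immediate. For the term with $w_2$, use
\[
\Big(\int n_1n_3|w_2|\dd\Pi_{k_0}\Big)^2\lesssim\br{k_0}^2\|n\|_{X^{m_0}}^2\int n_1n_3w_2^2\dd\Pi_{k_0},
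\]
integrate against $\br{k_0}^{2m}\approx\br{k_2}^{2m}$, and apply the symmetry $(02)(13)$. The same symmetry gives
\[
\int\phi^2wL_nw\dd k=-\frac12\int n_1n_3\big[(\phi_0w_0-\phi_2w_2)^2-(\phi_0-\phi_2)^2w_0w_2\big]\dd\Pi .
\]
Since $|\om\partial_\om\log\phi|\leq2m$, we have $(\phi_0-\phi_2)^2|w_0w_2|\lesssim(d/A)^2(\phi_0^2w_0^2+\phi_2^2w_2^2)$. This proves (ii).

\medskip
{\bf Step Three: the proof of (iii).} By \eqref{e:m1} with $h=\br\om^{4-\gamma}$, there is a universal $\gamma\geq4$ such that $\int\br M^{-\gamma}\dd\Pi_{k_0}\lesssim1$. Set $r=\gamma/4+1$. By Cauchy-Schwarz, the square of the norm in (iii) is at most a multiple of
\[
\int\br A^{4r}\br M^\gamma w_i^2n_j^2n_l^2\dd\Pi .
\]
Apply the symmetry of $\Pi$ that sends $i$ to $0$. If $\{j,l\}\neq\{0,2\}$, this pair is sent to $\{1,2\}$ or $\{2,3\}$, and \eqref{e:m2} with $h=n^2$ gives the claim. If $\{j,l\}=\{0,2\}$, the symmetry exchanges $A$ and $B$, and \eqref{e:m1} bounds the integral by
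\[
\int\br A^\gamma\br B^{4r+\gamma}w_0^2n_1^2n_3^2\dd\Pi\lesssim\|n\|_{X^{m_0}}^4\int\br k^{\gamma/2+2}w^2\dd k=\|n\|_{X^{m_0}}^4\|w\|_{L^{2,r}}^2 .
\]
We have used only upper bounds on $\Pi$ and its symmetries, which $\1_{M\leq N}\Pi$ shares.
\end{proof}

\subsection{Bounds for isotropic spectra: the proof of Proposition \ref{p:upper}.(iv)}

\begin{proof}
Let $\om_0=a$, and let $b$ stand for $\om_1$ or $\om_3$. Recall that $\om_2\in[a/2,2a]$. By \eqref{e:SLp} and Cauchy-Schwarz, first in $\Delta$ and then in $b$,
\[
\int n_2(n_1+n_3)\dd\Pi_{k_0}\lesssim\frac{J_\infty^{1/2}}{a^{12}}\int M^{15/2}\mu^{13}n(b)\dd b\lesssim\frac{J_\infty}{a^{12}}\Big(\int\frac{M^{15}\mu^{26}}{b^{18}}\dd b\Big)^{1/2}\lesssim J_\infty .
\]
Using $n_1n_3\leq n_1^2+n_3^2$ and $|d|\lesssim\mu^2/M$, we also get
\[
\int(d/A)^2n_1n_3\dd\Pi_{k_0}\lesssim a^{-5}\int M^5\mu^{18}n(b)^2\dd b\leq J_\infty .
\]
Thus $\cA[n]\lesssim J_\infty$.

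Next, $\log(2/x)\leq\log(2/\eta)+2\sqrt{\eta/x}$ for $\eta\in(0,1)$, and $M^8\mu^{12}\lesssim a^{10}b^{10}$. Lemma \ref{l:S}.(i) therefore gives
\[
|V_n(a)|\lesssim a^7\Big(\log\frac2\eta\int_{a/2}^{2a}n\dd\om+\sqrt\eta\,a\|n\|_{L^\infty}\Big)\int b^{10}n(b)\dd b .
\]
The choice $\sqrt\eta=(1+a)^{-8}(2+\|n\|_{L^\infty})^{-1}$ yields the second bound.
\end{proof}

\subsection{The logarithmic lower bound: the proof of Proposition \ref{p:lower}}

\begin{proof}
Let $a=e^y$, $F=n+\lambda$, and $\varphi(\om)=\om^{-2}\chi(\log\om-y)$. Then
\begin{equation}\label{e:phi}
\int\om^3\varphi^2\dd\om=1,\qquad\int\om^4\varphi\varphi'\dd\om=-2,\qquad\int\om^5(\varphi')^2\dd\om=\int(\chi'-2\chi)^2\leq5 .
\end{equation}
By Proposition \ref{p:local}, $g$ is $C^1$ and $\partial_tg=\int\om^3\varphi^2F^{-1}Q(n)\dd\om$. We have $L_nn=L_nF$ and $0\leq n\leq F$. Symmetrize the term with $L_n$ under $(02)(13)$, and discard the term $n_2n_3$ in $V_n$. This gives $\partial_tg\geq\cF-\cD-\cV$, where
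\[
\begin{gathered}
\cF=\frac12\iiint Sn_1n_3\Big(\varphi_0\sqrt{F_2/F_0}-\varphi_2\sqrt{F_0/F_2}\Big)^2,\\
\cD=\frac12\iiint Sn_1n_3(\varphi_0-\varphi_2)^2,\qquad\cV=\iiint S\varphi_0^2n_1n_2,
\end{gathered}
\]
and the integrals are with respect to $\mathrm d\om_0\dd\om_1\dd\om_3$.

\medskip
{\bf Step One: estimating $\cD$ and $\cV$.} On the set where $\om_1,\om_3\leq\eps_0\om_0$, we have $|\Delta|\leq\eps_0\om_0$, and so
\[
(\varphi_0-\varphi_2)^2\leq\Delta^2\big(\varphi'(\om_0)^2+C\eps_0a^{-6}\1_{|\log\om_0-y|\leq3}\big).
\]
By Lemma \ref{l:S}.(ii), \eqref{e:phi}, and Lemma \ref{l:J}.(ii), the contribution of this set to $\cD$ is at most
\[
(5+C\eps_0)\max_{|\log\om-y|\leq3}D^+(\om)\leq6J+CJ',
\]
after decreasing $\eps_0$ if necessary. On the rest of the support of the integrand, $\om_0\approx a$ and $\om_1\approx\om_3\approx B\gtrsim a$. There, $S\Delta^2\lesssim a^{16}B^6$ by Lemma \ref{l:S}.(i), and $(\varphi_0-\varphi_2)^2\lesssim a^{-6}\Delta^2$. Integrating in $\om_0$ and using $a^{11}B^6\lesssim aB^{16}$, we bound this contribution by
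\[
Ca\Big(\int_{\om\gtrsim a}\om^8n\dd\om\Big)^2\lesssim E(y).
\]
In $\cV$, fix $\om_2\approx a$ and $\om_1=b$, and integrate in $\Delta$ using \eqref{e:SLp}. Since $a^{-4}M^7\mu^{14}\lesssim a^9b^8\min\{1,b/a\}^6$, we get $\cV\lesssim E(y)$. Lemma \ref{l:J}.(iii) now gives
\begin{equation}\label{e:gF}
\partial_tg\geq\cF-6J-CJ' .
\end{equation}
As $\cF\geq0$ and $J'\leq2J$, this proves (i).

\medskip
{\bf Step Two: a lower bound on $\cF$ that is linear in $\log F$.} Let $\eps=\beta/a\leq\eps_1$, where $\eps_1\leq e^{-2}\eps_0$, and let $I=[e^{-2}a,e^2a]$. Write $\om=\om_0$ and
\[
\mathrm d\nu=(\om_1\om_3)^8n_1n_3\1_{\om_1,\om_3\leq\beta}\dd\om_1\dd\om_3,\qquad P(\om;\om_1,\om_3)=\frac{\om\,\vartheta_-(\zeta)}{D_\beta^-(\om)} .
\]
Then $\int P\dd\nu=1$ for each $\om\in I$. The jump $\Delta=\om_1-\om_3$ does not depend on $\om$, and $|\Delta|\leq\eps a$ on the support of $\nu$.

If $\varphi_0\varphi_2>0$, let $h=\log(F_2/F_0)-\log(\varphi_2/\varphi_0)$. For every $\alpha\in\R$, the square in $\cF$ equals
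\[
4\varphi_0\varphi_2\sinh^2(h/2)\geq\varphi_0\varphi_2h^2\geq\varphi_0\varphi_2(2\alpha h-\alpha^2).
\]
If $\varphi_0\varphi_2=0$, we read the last expression as zero, and it is still a lower bound for the square. We restrict $\cF$ to $\om\in I$ and $\om_1,\om_3\leq\beta$. By Lemma \ref{l:S}.(ii), we may then replace $\frac12Sn_1n_3\dd\om_1\dd\om_3$ by the smaller measure $\om^5D_\beta^-(\om)\Delta^{-2}P\dd\nu$. After that, we take $\alpha=-v\Delta/(2\om D_\beta^-(\om))$. The result is $\cF\geq I_1+I_2+I_3$, where
\[
\begin{gathered}
I_1=-v\iint P\om^4\varphi_0\varphi_2\frac{\log F_2-\log F_0}\Delta\dd\om\dd\nu,\qquad
I_2=v\iint P\om^4\varphi_0\varphi_2\frac{\log(\varphi_2/\varphi_0)}\Delta\dd\om\dd\nu,\\
I_3=-\frac{v^2}4\iint\frac{P\om^3\varphi_0\varphi_2}{D_\beta^-(\om)}\dd\om\dd\nu .
\end{gathered}
\]
The integrals in $\om$ are taken first.

\medskip
{\bf Step Three: estimating $I_2$ and $I_3$.} Since $|\varphi_2-\varphi_0|\lesssim\eps a^{-2}$, \eqref{e:phi} gives
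\[
I_3\geq-(1+C\eps)\frac{v^2}{4D_\beta}\geq-\frac{v^2}{3D_\beta}
\]
if $\eps_1$ is small. Next, $\varphi_0\varphi_2\log(\varphi_2/\varphi_0)$ lies between $\varphi_0(\varphi_2-\varphi_0)$ and $\varphi_2(\varphi_2-\varphi_0)$. It therefore equals $\Delta\,(\varphi\varphi'(\om)+O(\eps a^{-5}))$, and \eqref{e:phi} gives $I_2\geq-(2+C\eps)v$.

\medskip
{\bf Step Four: estimating $I_1$.} We have no regularity for $F$, so we move the difference quotient to the other factor. For fixed $\om_1$ and $\om_3$, the function $\psi(\om)=P\om^4\varphi(\om)\varphi(\om+\Delta)$ is smooth and supported in the interior of $I$. Hence
\[
I_1=v\iint\frac{\psi(\om)-\psi(\om-\Delta)}\Delta\log F(\om)\dd\om\dd\nu .
\]
Let $\Lambda=a\exp(-a|\om_1^{-1}-\om_3^{-1}|)$, so that $\int\Lambda\dd\nu=2J_\beta\leq2J$. For $j\leq2$ and $\om\in I$, we have $a^j|\partial_\om^j(\om\vartheta_-(\zeta))|\lesssim\Lambda$, and thus $a^j|\partial_\om^jD_\beta^-|\lesssim J$. It follows that $D_\beta\lesssim J$ and $a^j|\partial_\om^jP|\lesssim\Lambda J^2D_\beta^{-3}$. By Taylor's theorem,
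\[
\Big|\frac{\psi(\om)-\psi(\om-\Delta)}\Delta-\partial_\om(P\om^4\varphi^2)\Big|\lesssim\frac\eps a\,\Lambda J^2D_\beta^{-3}\,\1_{|\log\om-y|\leq3}.
\]
Since $\int P\dd\nu=1$, the main term contributes
\[
v\int\partial_\om\big[\chi(\log\om-y)^2\big]\log F\dd\om=v(5-\partial_yg).
\]
For the error, $|\log F|\leq|\log\lambda|+n$ and $y\geq0$ give $a^{-1}\int_{|\log\om-y|\leq3}|\log F|\dd\om\lesssim|\log\lambda|+\cE$. Therefore
\[
I_1\geq v(5-\partial_yg)-C\eps v(J/D_\beta)^3(\cE+|\log\lambda|).
\]
Inserting the bounds on $I_1$, $I_2$, and $I_3$ into \eqref{e:gF}, and recalling that $J/D_\beta\gtrsim1$, we obtain \eqref{e:HJ}.
\end{proof}

\appendix

\section{The interaction coefficient}

\begin{proof}[Proof of Lemma \ref{l:T}]
The triangle inequality gives
\begin{equation}\label{e:denominators}
(\om_0+\om_1)^2-|k_0+k_1|\geq2\om_0\om_1,\qquad
0\leq\frac{(\om_0-\om_j)^2}{|k_0-k_j|-(\om_0-\om_j)^2}\leq\frac{|\om_0-\om_j|}{2\min\{\om_0,\om_j\}}
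\end{equation}
for $j=2,3$. Hence $T$ is continuous, and (i) and (ii) hold when $M/\mu$ is bounded. In the configuration of (iii), with $A\geq B$, formula \eqref{e:W} reads
\[
W=4(A-B)A^4B^3+4A^4B^4-\tfrac12A^2B^2\big[(A+B)^4-(A-B)^4\big]=-4A^3B^5,
\]
so $T=A^2B^4$. By symmetry and homogeneity, it remains to prove (ii) for $B=1$ and large $A$, which also gives (i).

Set $u=K\cdot p/A^2$ and $w=2Ad$. Both are bounded, by \eqref{e:identities} and \eqref{e:geometry}. We compute $W$ up to $O(A^2)$.

\medskip
{\bf The quotients.} By \eqref{e:denominators}, the quotient with $j=2$ is $O(A^{-1}|d|\cdot A^4)=O(A^2)$. For $j=1$, \eqref{e:identities} gives $Z_{01}=Z_++Z_-$ and $Z_{23}=Z_+-Z_-$, where
\[
\begin{aligned}
Z_+&=A^2(1-u)+|q|^2+(A^2-4A+1)d^2+d^4=A^2(1-u)+|q|^2+\tfrac14w^2+O(A^{-1}),\\
Z_-&=2d(A-1)(A^2+1+2d^2)=w(A^2-A+1)+O(A^{-1}).
\end{aligned}
\]
Moreover, $|k_0+k_1|=|K+p|=A^2+u+O(A^{-2})$, so
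\[
\frac{2(A+1)^2}{(A+1)^2-|K+p|}=A+\frac{3+u}2+\frac{(1+u)^2}{4A}+O(A^{-2}).
\]
The quotient with $j=1$ is therefore $-(b_5A^5+b_4A^4+b_3A^3)+O(A^2)$, with
\[
b_5=(1-u)^2-w^2,\qquad b_4=2w^2+\tfrac12(3+u)b_5,\qquad b_3=2(1-u)|q|^2+\tfrac14(1-u^2)(1-u^2+w^2).
\]
The substitution $(A,K)\mapsto(-A,-K)$ exchanges $(\sigma_0,\xi_0)$ and $(\sigma_2,\xi_2)$ and preserves \eqref{e:identities}. The computation above does not use the sign of $A$, so the quotient with $j=3$ is obtained from it by $(A,u,w)\mapsto(-A,-u,-w)$. The three quotients add up to
\[
4uA^5-(3+u^2+w^2)A^4+4u|q|^2A^3+O(A^2).
\]

\medskip
{\bf The polynomial terms.} By \eqref{e:identities}, $K\cdot q=A^2w+O(A^{-2})$, $|K|^2=A^4+O(1)$, and $|p|^2=1-|q|^2+O(A^{-2})$. Up to $O(A^2)$, the second terms in the bracket of \eqref{e:W} add up to $(u^2-w^2+\frac12-|q|^2)A^4$, and the third terms add up to
\[
-\tfrac12(A^2u-|q|^2)(A+1)^4+\tfrac12(A^2u+|q|^2)(A-1)^4=-4uA^5+|q|^2A^4-4uA^3+O(A^2).
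\]
The second line of \eqref{e:W} equals $(\frac52+2w^2)A^4+O(A^2)$.

In the total, the coefficients of $A^5$ and $A^4$ vanish, and $W=-4u|p|^2A^3+O(A^2)$. Since $\om_0\om_1\om_2\om_3=A^2+O(1)$, we conclude that $T=|p|^2K\cdot p+O(A)$.
\end{proof}

\end{document}
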